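# Finite-Codimension Stability of Choptuik's Critical Solution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the spherically symmetric Einstein–scalar field equations near the discretely self-similar solution observed by Choptuik and constructed by Reiterer and Trubowitz. A non-resonance condition on the two scaling factors of this solution makes the linearized problem Fredholm, so only finitely many modes fail to decay. We then prove nonlinear stability of finite codimension near the past light cone of the singularity. The data that converge exponentially to Choptuik's solution form a $C^1$-manifold of finite codimension, in which smooth data are dense. The codimension does not change if a mass, a cosmological constant or any smooth potential is added. We do not compute the codimension. Assuming the numerically observed spectrum, we also derive universality and log-periodic scaling of near-critical solutions.

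## 1 Introduction

### 1.1 Problem and main results

We study the Einstein–scalar field equations
$$\operatorname{Ric}(\mathbf g)=2\,d\phi\otimes d\phi+2\varepsilon V(\phi)\,\mathbf g,\qquad \Box_{\mathbf g}\phi=\varepsilon V'(\phi)\tag{1.1}$$
for $\phi=\phi(u,v)$ and spherically symmetric metrics
$$\mathbf g=-\Omega^2(u,v)\,du\,dv+r^2(u,v)\,d\omega^2,\qquad u\le v,\tag{1.2}$$
with a regular center:
$$r=0,\quad \Omega=2\partial_vr\qquad\text{for }u=v.\tag{1.3}$$
Here $d\omega^2$ is the round metric on the two-sphere, $V\in C^\infty(\mathbb R)$ is fixed, and $\varepsilon$ is a small parameter. The case $\varepsilon=0$ is the massless field. Multiplying all lengths by $\alpha$ replaces $\varepsilon$ by $\alpha^{-2}\varepsilon$, so smallness of $\varepsilon$ restricts only the length scale of the data.

Our starting point is the following result, stated with $u,v$ in place of the original $u_+,u_-$.

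**Theorem (Reiterer and Trubowitz [15]).** *There are constants $K=1.722726\ldots$ and $\mu=0.168307\ldots$ and a solution $(r_*,\Omega_*,\phi_*)$ of (1.1)–(1.3) with $\varepsilon=0$, which is real analytic on $\{u<0,\ u\le v<|u|/81\}$. The dilation $(u,v)\mapsto e^{-2\pi\mu}(u,v)$ changes the sign of $\phi_*$ and multiplies the metric by $e^{-2K}$. The scalar curvature $R_*$ does not vanish identically.*

This is Choptuik's solution. It is singular at the origin, and $v=0$ is the past light cone of the singularity. Over a full period of $\phi_*$, coordinates shrink by $q:=e^{-4\pi\mu}$ and lengths by $\sigma:=e^{-2K}$. We have $\sigma<q<1$ and the *non-resonance condition*
$$q^2/\sigma=0.456\ldots<1.\tag{1.4}$$

Informally, we show that there is a finite number $n$ such that

- apart from symmetries, Choptuik's solution has exactly $n$ linear modes that do not decay;
- after adjusting $n$ parameters, every small perturbation of its data produces a singularity with the same self-similar profile.

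To state this precisely, we use the unknown $z=(h,\lambda)$, where $\lambda=\partial_vr$ and $h=\partial_v(r\phi)/\lambda$. Given $z$ with $\lambda>0$, set
$$\begin{gathered}
r=\int_u^v\lambda,\qquad \phi=\frac1r\int_u^v h\lambda,\qquad g=\exp\int_u^v\frac{(h-\phi)^2\lambda}{r},\qquad \tilde g=\frac1r\int_u^v\big(1-2\varepsilon r^2V(\phi)\big)g\lambda,\\
\lambda^\circ(u)=\lambda(u,u),\qquad b=\lambda^\circ\,\partial_v\tilde g/\lambda,\qquad \Omega^2=4\lambda^\circ g\lambda .
\end{gathered}\tag{1.5}$$
The integrals are taken in the second variable at fixed $u$. In Section 2 we check that (1.1)–(1.3) is then equivalent to
$$\partial_uh=b\,(h-\phi)-\varepsilon\lambda^\circ r g\,V'(\phi),\qquad \partial_u\lambda=-b\,\lambda .\tag{1.6}$$
We also check that $\lambda_*>0$ on a wedge $\{u<0,\ u\le v\le\delta_0|u|\}$ with $\delta_0>0$. Fix $\delta\in(0,q\delta_0/2)$ and put
$$T=\{(u,v):\ -1\le u\le -q/2,\ u\le v\le\delta\}.$$

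**Definition 1.1.** (i) We write $C^k=C^k([-1,\delta])$ and $X^k=C^k\times C^k$.

(ii) $Y^k$ is the space of scalar or $\mathbb R^2$-valued functions $f$ on $T$ for which $f,\partial_vf,\dots,\partial_v^kf$ are continuous. We let $\|f\|_{k,u}$ be the $C^k([u,\delta])$-norm of $f(u,\cdot)$, and $\|f\|_{Y^k}=\sup_u\|f\|_{k,u}$.

(iii) A solution on $T$ is a function $z\in Y^1$ with $\lambda>0$ that satisfies (1.6). Solutions on other regions are defined in the same way. A solution is smooth if it is $C^\infty$ in $(u,v)$ up to $u=v$.

Write $z_*^0=(h_*^0,\lambda_*^0)=z_*(-1,\cdot)$. We prescribe data on the outgoing cone $u=-1$:
$$z(-1,\cdot)=(h_0,\lambda_*^0).\tag{1.7}$$
The second component only fixes the coordinate $v$. The free datum $h_0$ is $\partial_r(r\phi)$, viewed as a function of the area radius.

Let $\ell$ be a smooth function with $\ell'>0$, and let $\alpha>0$, $c\in\mathbb R$. The transformation
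$$z\mapsto\big(h(\ell(u),\ell(v))+c,\ \ \alpha\,\ell'(v)\,\lambda(\ell(u),\ell(v))\big)\tag{1.8}$$
takes solutions for $(\varepsilon,V)$ to solutions for $(\alpha^{-2}\varepsilon,V(\cdot-c))$. We need two special cases.

- $Sz$ corresponds to $\ell(v)=qv$, $\alpha=1/\sigma$, $c=0$. It magnifies by one period, and $Sz_*=z_*$.
- For small $p\in\mathbb R^4$, $z^p$ corresponds to $\ell(v)=p_1+(1+p_2)v$, $\alpha=1+p_3$, $c=p_4$.

Finally, let $L$ be the map $w(-1,\cdot)\mapsto(Sw)(-1,\cdot)$, where $w$ solves the linearization of (1.6) at $z_*$ with $\varepsilon=0$. Spectral statements refer to complexified spaces.

**Theorem 1.2.** *For every $k\ge1$ the operator $L$ is bounded on $X^k$, and the following holds.*

*(i) $\zeta-L$ is Fredholm of index zero if $|\zeta|>q^{k+1}/\sigma$, and it is not Fredholm otherwise.*

*(ii) The spectrum of $L$ in $|\zeta|\ge1$ consists of finitely many eigenvalues of finite multiplicity. They do not depend on $k$, and their generalized eigenfunctions are smooth.*

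*(iii) Their total algebraic multiplicity is $n+4$ with $n\ge0$. The four eigenvalues $1/q,1,1,1$ come from the symmetries (1.8).*

Our main result is the nonlinear counterpart.

**Theorem 1.3.** *There are $\gamma\in(0,1)$, $\eta>0$, $\varepsilon_0>0$ and a neighborhood $\mathcal U$ of $h_*^0$ in $C^2$ with the following properties. For $|\varepsilon|<\varepsilon_0$, let $\mathcal M_\varepsilon$ be the set of all $h_0\in\mathcal U$ such that, for some $|p|\le\eta$, the solution of (1.6), (1.7) extends so that all $S^jz^p$ are defined on $T$ and*
$$\|S^jz^p-z_*\|_{Y^1}\le\eta\gamma^j\qquad\text{for all }j\ge1.\tag{1.9}$$

*(i) $\mathcal M_\varepsilon$ is a $C^1$-submanifold of codimension $n$. There is an $n$-dimensional space $H\subset C^\infty$, independent of $\varepsilon$ and $V$, such that for every $h_0\in\mathcal U$ the set $h_0+H$ meets $\mathcal M_\varepsilon$ in exactly one point. Smooth data are dense in $\mathcal M_\varepsilon$.*

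*(ii) The parameter $p$ is unique and is a $C^1$-function of the data, and*
$$|p|+\sup_{j\ge1}\gamma^{-j}\|S^jz^p-z_*\|_{Y^1}\le\mathrm{const}\,\big(\|h_0-h_*^0\|_{C^2}+|\varepsilon|\big).$$

*(iii) For $h_0\in\mathcal M_\varepsilon$, the center reaches the point $u=v=p_1$ in finite proper time, and the scalar curvature is unbounded there. The region just constructed contains a neighborhood of the past light cone of this point, with the vertex removed. It has no trapped spheres, and $\sup 2m/r<1$ on it, where $m$ is the Hawking mass.*

*(iv) If $h_0\in\mathcal M_\varepsilon\cap C^k$, then $\|S^jz^p-z_*\|_{Y^k}=O(\gamma^j)$. If $h_0$ is smooth, then so is the solution.*

The last theorem is conditional. Its hypothesis is the spectrum found numerically by Gundlach [8], whose results correspond to $\Lambda\approx10^4$, while $1/q\approx8.3$.

**Theorem 1.4.** *Suppose that $n=1$ and that the fifth eigenvalue satisfies $\Lambda>1/q$. Then there is a family $W_s$, $|s|\le s_0$, of solutions of the massless equations on $T$, with $W_0=z_*$ and $\partial_sW_s|_{s=0}\ne0$, for which the following holds after shrinking $\mathcal U$ and $\varepsilon_0$.*

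*Let $t\mapsto h_t\in C^2$ be a $C^1$-curve crossing $\mathcal M_\varepsilon$ transversally at $t=0$. Let $z_t$ be the corresponding solutions, and let $p$ belong to $h_0$. Then there is $\kappa\ne0$ such that*
$$S^jz^p_{t_j}\to W_s\ \text{ in }Y^1\quad\text{as }j\to\infty,\qquad t_j=\Lambda^{-j}s/\kappa .$$
*The limit depends neither on the curve nor on the potential.*

Thus near-critical solutions leave Choptuik's solution at a length scale comparable to $|t|^\beta$, where $\beta=\log(1/\sigma)/\log\Lambda$. Their shape at that scale is universal and periodic in $\log|t|$.

Choptuik [2] found this solution numerically at the threshold of black hole formation. The accepted explanation of his observations is that it is a fixed point of a renormalization map with a single relevant unstable direction [13, 8, 9]. The log-periodic structure was predicted in [8, 10], and the same behavior was seen for massive fields in [1].

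On the rigorous side, [15] proves existence and explicitly leaves perturbations open. Whether this solution governs the black hole threshold is posed as an open problem in [6]. To our knowledge, it was not known that its non-decaying modes are finite in number, or that it attracts a set of data of finite codimension. Theorems 1.2 and 1.3 settle both questions.

The closest stability results are those of Singh [16] and of Singh and Zheng [17, 18]. They concern Christodoulou's continuously self-similar solutions [4] with a small parameter, which have only finite regularity across the past light cone. Choptuik's solution is large, smooth and only discretely self-similar. For semilinear wave equations, stability of self-similar blowup by compact perturbation of a free evolution goes back to Donninger [7].

Our method comes from the work of Kmit and Recke [12] on time-periodic hyperbolic systems. They split the problem into a diagonal weighted shift, controlled by a non-resonance condition, and partial integral operators. The latter are not compact, but integrations along two transversal characteristic families compose to a compact operator. Discrete self-similarity is periodicity in logarithmic time, and the same splitting applies here. Two features differ: the coefficients are singular at the center, and a characteristic takes the place of the second reflecting boundary.

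The variable $h$ and the formulas for $g$ and $\tilde g$ are Christodoulou's [3]. We keep $\lambda$ as a second unknown. This straightens the characteristics, so the renormalization map loses no derivatives.

Section 1.2 comments on the scope of the results. Section 2 derives (1.6), and Section 3 constructs the renormalization map. Theorem 1.2 is proved in Section 4, Theorem 1.3 in Sections 5 and 6, and Theorem 1.4 in Section 7.

### 1.2 Some remarks

**Remark 1.5 about the non-resonance condition (1.4).** The diagonal part of $L$ acts on scalar perturbations as $a\mapsto(q/\sigma)a(q\,\cdot)$. The function $\max\{v,0\}^s$ is an eigenfunction of this map with eigenvalue $q^{s+1}/\sigma$. It grows exactly when
$$\operatorname{Re}s<K/(2\pi\mu)-1=0.629\ldots$$
Condition (1.4) says that this threshold is less than one. Below the threshold one meets the blue-shift mechanism behind Christodoulou's instability theorem for rough data [5]; see also [14, 16]. Such a threshold for Choptuik's solution is anticipated in [9].

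**Remark 1.6 about what is not proved.** We give no numerical bound for $n$, and we do not prove $n\ge1$. Hence the conjecture $n=1$ remains open. We also do not continue the solutions up to the future light cone of the singularity, because the solution of [15] does not reach that far. So we make no claim about visibility from infinity. All perturbations are spherically symmetric.

**Remark 1.7 about asymptotically flat data.** The values of the data for $v>\delta$ do not influence the region considered. For $\varepsilon=0$, Theorem 1.3 therefore applies to every asymptotically flat extension of $h_0$.

## 2 Integration along characteristics

The angular and the $vv$-components of the Einstein equations, together with the wave equation, read
$$\partial_v(r\partial_ur)=-\tfrac14\Omega^2\big(1-2\varepsilon r^2V(\phi)\big),\tag{2.1}$$
$$\partial_v(\Omega^{-2}\partial_vr)=-r\,\Omega^{-2}(\partial_v\phi)^2,\tag{2.2}$$
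$$\partial_u\partial_v(r\phi)=\phi\,\partial_u\partial_vr-\tfrac14\varepsilon r\Omega^2V'(\phi).\tag{2.3}$$

Consider a smooth solution of (1.1)–(1.3) with $\lambda>0$. Define $g$ by $\Omega^2=4\lambda^\circ g\lambda$. By (1.3), $g=1$ at the center. Since $r\partial_v\phi=(h-\phi)\lambda$, integration of (2.2) gives the formula for $g$ in (1.5). Integration of (2.1) gives
$$\partial_ur=-\lambda^\circ\tilde g,\qquad 1-\frac{2m}r=-\frac{4\,\partial_ur\,\partial_vr}{\Omega^2}=\frac{\tilde g}g.\tag{2.4}$$
Differentiating the first identity in $v$ yields $\partial_u\lambda=-b\lambda$. Then (2.3) becomes the equation for $h$ in (1.6).

Conversely, let $z$ be a smooth solution of (1.6). Then
$$\partial_ur=-\lambda^\circ+\int_u^v\partial_u\lambda=-\lambda^\circ\tilde g,$$
and (1.3), (2.1)–(2.3) follow by reversing these steps. Let $\mathcal E$ be the difference between the Einstein tensor and twice the energy-momentum tensor. By (2.1) and (2.2), $\mathcal E_{uv}=\mathcal E_{vv}=0$. By (2.3), $\mathcal E$ is divergence free. The $v$-component of the divergence shows that the angular part of $\mathcal E$ vanishes, because $\lambda\neq0$. The $u$-component then gives $\partial_v(r^2\mathcal E_{uu})=0$. As $r^2\mathcal E_{uu}$ vanishes at the center, we get $\mathcal E=0$.

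It remains to check the sign of $\lambda_*$. Equation (2.1) can be written as $\partial_u(r_*\lambda_*)=-\Omega_*^2/4<0$. For $v<0$ the function $r_*\lambda_*$ vanishes at $u=v$, so it is positive for $u<v$. On $v=0$ it is nonnegative by continuity and strictly decreasing in $u$, hence positive. At the center $\lambda_*=\Omega_*/2>0$. Self-similarity and compactness now provide $\delta_0$.

## 3 Abstract representation of (1.6)

Let $F(z,\varepsilon,c)$ be the right-hand side of (1.6) with $V$ replaced by $V(\cdot-c)$. For $\varepsilon=0$ it does not depend on $c$. The problem with data $z_0\in X^1$ is
$$z=z_0+JF(z,\varepsilon,c),\qquad (Jf)(u,v)=\int_{-1}^uf(u',v)\,du'.\tag{3.1}$$
Write $F'=\partial_zF(z_*,0,0)$. Throughout, $k\ge1$.

**Lemma 3.1.** *$F$ is a $C^\infty$-map from $\{z\in Y^k:\lambda>0\}\times\mathbb R^2$ to $Y^k$. Locally uniformly in $(z,\varepsilon,c)$,*
$$\|\partial_zF(z,\varepsilon,c)w\|_{k,u}\le\mathrm{const}\,\|w\|_{k,u}.\tag{3.2}$$
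*If $w\in Y^k$ and if $\|w\|_{Y^1}$, $\varepsilon$, $c$ are below a bound independent of $k$, then*
$$\|F(z_*+w,\varepsilon,c)-F(z_*,0,0)-F'w\|_{k,u}\le\mathrm{const}_k\big((\|w\|_{1,u}+|\varepsilon|)\|w\|_{k,u}+|\varepsilon|\big).\tag{3.3}$$

**Proof.** Put $y=v-u$ and $(A_if)(u,v)=\int_0^1s^if(u,u+sy)\,ds$. Then
$$\partial_v^kA_if=A_{i+k}\partial_v^kf,\qquad \partial_v(yA_if)=f-iA_if.\tag{3.4}$$
In particular, $A_i$ is bounded on $Y^k$.

Suppose that $f_1,f_2\in Y^k$ vanish at $y=0$. Then $a_i:=f_i/y=A_0\partial_vf_i\in Y^{k-1}$. The function $Q(f_1,f_2):=f_1f_2/y$ satisfies
$$\partial_vQ(f_1,f_2)=a_1\partial_vf_2+a_2\partial_vf_1-a_1a_2 .$$
Hence $Q(f_1,f_2)\in Y^k$, and
$$\|Q(f_1,f_2)\|_{k,u}\le\mathrm{const}\,\big(\|f_1\|_{1,u}\|f_2\|_{k,u}+\|f_1\|_{k,u}\|f_2\|_{1,u}\big).\tag{3.5}$$

Set $\bar\lambda=A_0\lambda$ and $\vartheta=Q(h-\phi,h-\phi)$. Integration by parts gives $rg-\int_u^vg\lambda=\int_u^vg(h-\phi)^2\lambda$. Therefore (1.5) becomes
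$$\begin{gathered}
r=y\bar\lambda,\qquad \phi=A_0(h\lambda)/\bar\lambda,\qquad g=\exp\big(yA_0(\vartheta\lambda/\bar\lambda)\big),\\
b=\lambda^\circ\Big[\bar\lambda^{-2}A_1\big(g\lambda(\vartheta+2\varepsilon r\bar\lambda V)\big)-2\varepsilon rgV\Big],
\end{gathered}\tag{3.6}$$
where $V$ is evaluated at $\phi-c$.

So $F$ is built from finitely many bounded linear maps, products, the bilinear map $Q$, and compositions with smooth functions. Each of these operations is smooth on $Y^k$. Each acts on every slice $u=\mathrm{const}$ separately, with bounds uniform in $u$. This proves smoothness and (3.2).

Moreover, $F$ is affine in $\varepsilon$. Expand each operation to first order about its smooth background value. The remainders are bounded by (3.5) and Moser's inequalities for products and compositions. This gives (3.3). □

**Lemma 3.2.** *There is a neighborhood $\mathcal O$ of $(z_*^0,0,0)$ in $X^1\times\mathbb R^2$ on which (3.1) has a unique solution $z\in Y^1$. If $z_0\in X^k$, then $z\in Y^k$. The solution map is $C^\infty$ in these spaces, and*
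$$\|z-z_*\|_{Y^k}\le\mathrm{const}_k\big(\|z_0-z_*^0\|_{X^k}+|\varepsilon|\big).\tag{3.7}$$

**Proof.** We have $\|Jf\|_{k,u}\le\int_{-1}^u\|f\|_{k,u'}\,du'$. With (3.2), this gives $\|(J\partial_zF)^i\|\le\mathrm{const}^i/i!$. Thus $I-J\partial_zF$ is invertible on $Y^k$ at every $z\in Y^k$ with $\lambda>0$. The implicit function theorem gives existence for $k=1$, and it gives smooth dependence near any solution in $Y^k$. Uniqueness follows from (3.2) and Gronwall's inequality.

If $z_0\in X^k$, contraction on a short $u$-interval shows that $z$ is initially $C^k$ in $v$. As long as this is so, (3.2), (3.3) and Gronwall's inequality give the bound (3.7). The solution therefore stays $C^k$ in $v$ on all of $T$. □

The *renormalization map* is
$$\mathcal R(z_0,\varepsilon,c)=(Sz)(-1,\cdot)=\Big(h(-q,q\,\cdot),\ \frac q\sigma\lambda(-q,q\,\cdot)\Big).$$
It is a smooth map $\mathcal O\to X^1$, with $\mathcal R(z_*^0,0,c)=z_*^0$ and $\partial_z\mathcal R(z_*^0,0,c)=L$. The function $Sz$ solves the system with parameters $(\sigma^2\varepsilon,c)$.

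Put $N(w_0,\varepsilon,c)=\mathcal R(z_*^0+w_0,\varepsilon,c)-z_*^0-Lw_0$. The difference between $z-z_*$ and the linearized solution is $(I-JF')^{-1}J$ applied to the remainder in (3.3). Hence, by (3.7),
$$\|N(w_0,\varepsilon,c)\|_{X^k}\le\mathrm{const}_k\big((\|w_0\|_{X^1}+|\varepsilon|)\|w_0\|_{X^k}+|\varepsilon|\big).\tag{3.8}$$

## 4 Fredholm property

In this section we prove Theorem 1.2. Boundedness of $L$ follows from Lemma 3.2.

For $w=(w_1,w_2)$, let a dot denote the derivative at $z_*$ in the direction $w$. Then
$$F'w=(b_*w_1,\,-b_*w_2)+Bw,\qquad Bw=\big(\dot b\,(h_*-\phi_*)-b_*\dot\phi,\ -\dot b\,\lambda_*\big).$$
The operator $B$ integrates along outgoing characteristics, and $J$ integrates along incoming ones. The first gains no regularity in $u$, and the second gains none in $v$. We show that their product is compact. Introduce
$$Z^k=\{f\in Y^k:\ yf\in Y^{k+1}\},\qquad \|f\|_{Z^k}=\|f\|_{Y^k}+\|yf\|_{Y^{k+1}}.$$

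**Lemma 4.1.** *$B:Y^k\to Z^k$ is bounded.*

**Proof.** The space $Z^k$ contains $Y^{k+1}$ and is preserved by multiplication with smooth functions. By (3.4), each $A_i$ is bounded from $Y^k$ to $Z^k$. From (3.6) we obtain
$$\dot\phi=\bar\lambda_*^{-1}\big(A_0(\lambda_*w_1+h_*w_2)-\phi_*A_0w_2\big),$$
$$\dot b=b_*\Big(\frac{w_2(u,u)}{\lambda_*^\circ}-\frac{2A_0w_2}{\bar\lambda_*}\Big)+\lambda_*^\circ\bar\lambda_*^{-2}A_1\big((g\lambda\vartheta)^{\displaystyle\cdot}\big).$$
The function $w_2(u,u)$ does not depend on $v$, so it lies in $Y^{k+1}$. The map $w\mapsto(g\lambda\vartheta)^{\displaystyle\cdot}$ is bounded on $Y^k$ by the proof of Lemma 3.1. Thus $\dot\phi$ and $\dot b$ are bounded in $Z^k$ by $\mathrm{const}\,\|w\|_{Y^k}$. □

**Lemma 4.2.** *$J:Z^k\to Y^k$ is compact.*

**Proof.** Let $\|f\|_{Z^k}\le1$ and $f_k=\partial_v^kf$. For $y>0$ we have
$$y\,\partial_vf_k=\partial_v^{k+1}(yf)-(k+1)f_k,$$
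so $|\partial_vf_k|\le(k+2)/y$. Let $(u,v)$ and $(u,v+d)$ lie in $T$, with $d>0$. Then
$$|Jf_k(u,v+d)-Jf_k(u,v)|\le\int_{-1}^u\min\Big\{2,\frac{(k+2)d}{v-u'}\Big\}\,du'\le\mathrm{const}\;d\,(1+|\log d|).$$
Also $|\partial_uJf_k|\le1$. The lower $v$-derivatives of $Jf$ are uniformly Lipschitz. Hence all $\partial_v^iJf$ with $i\le k$ are bounded and equicontinuous, and the Arzelà–Ascoli theorem applies. □

**Proof of Theorem 1.2 (i).** Let $Ew=(\lambda_*w_1,\,w_2/\lambda_*)$, and let $E_0$ be the same multiplier at $u=-1$. Since $\partial_u\lambda_*=-b_*\lambda_*$, the linearized equation $\partial_uw=F'w$ with data $w_0$ is equivalent to
$$Ew=E_0w_0+JEBw.$$
Evaluate this at $(-q,qv)$ and use $\lambda_*(-1,v)=(q/\sigma)\lambda_*(-q,qv)$. We get $L=C+D$, where
$$C=E_0^{-1}\begin{pmatrix}(q/\sigma)U&0\\0&U\end{pmatrix}E_0,\qquad Ua=a(q\,\cdot),$$
$$Dw_0=E_0^{-1}\begin{pmatrix}q/\sigma&0\\0&1\end{pmatrix}(JEBw)(-q,q\,\cdot).$$
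The map $w_0\mapsto w$ is bounded from $X^k$ to $Y^k$. By Lemmas 4.1 and 4.2, $D$ is compact. It therefore suffices to prove the assertion for $C$.

The space $C^k$ is the sum of two $U$-invariant subspaces. One consists of the polynomials of degree less than $k$. The other consists of the functions whose derivatives of order less than $k$ vanish at $0$. On the second, $\|a^{(k)}\|_\infty$ is an equivalent norm, in which $\|U\|\le q^k$. Since $q/\sigma>1$, the operator $\zeta-C$ is Fredholm of index zero for $|\zeta|>q^{k+1}/\sigma$.

If $0<|\zeta|<q^{k+1}/\sigma$, the equation $q^{s+1}/\sigma=\zeta$ has infinitely many solutions $s$, all with $\operatorname{Re}s>k$. The functions $\max\{v,0\}^s$ then give an infinite-dimensional kernel of $\zeta-C$. The remaining values of $\zeta$ are covered because the set of Fredholm operators is open. □

**Proof of Theorem 1.2 (ii).** By the analytic Fredholm theorem, the spectrum of $L$ on $X^k$ in $|\zeta|>q^{k+1}/\sigma$ consists of isolated eigenvalues of finite multiplicity. By (1.4), we can fix $\gamma\in(q^2/\sigma,1)$ such that $L$ has no spectrum on $X^1$ in $\gamma\le|\zeta|<1$. Note that $\sigma^2<\gamma$.

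In this annulus $\zeta-L$ is injective on $X^k$, hence bijective by (i). Therefore the finite-rank projection
$$P=I-\frac1{2\pi i}\oint_{|\zeta|=\gamma}(\zeta-L)^{-1}d\zeta$$
on $X^1$ restricts to the corresponding projection on $X^k$. Since $X^k$ is dense in $X^1$, we have $PX^1=PX^k\subset X^k$ for all $k$. □

For later use, note that the spectral radius of $L$ on $\ker P\cap X^k$ is less than $\gamma$.

We turn to the symmetries. For smooth $f$, apply (1.8) to $z_*$ with $\ell=\mathrm{id}+tf$ and differentiate at $t=0$. This gives the linearized solution
$$w_f=\big(f(u)\partial_uh_*+f(v)\partial_vh_*,\ \ f(u)\partial_u\lambda_*+\partial_v(f(v)\lambda_*)\big).$$
Put $\Gamma f=w_f(-1,\cdot)$. Self-similarity gives
$$L\Gamma f=\Gamma\big(q^{-1}f(q\,\cdot)\big).\tag{4.1}$$
Together with the variations of $\alpha$ and $c$, we obtain
$$e_1=\Gamma1,\qquad e_2=\Gamma v,\qquad e_3=(0,\lambda_*^0),\qquad e_4=(1,0).$$
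These satisfy $Le_1=e_1/q$ and $Le_i=e_i$ for $i=2,3,4$. Let $G\subset\operatorname{ran}P$ be their span. The next lemma contains Theorem 1.2 (iii).

**Lemma 4.3.** *We have $\dim G=4$ and $\operatorname{ran}P=G+\{P(a,0):a\in C^\infty\}$.*

**Proof.** The function $h_*$ is analytic and changes sign under dilation by $\sqrt q$. It is not identically zero, because $R_*\not\equiv0$.

Suppose $e_1=0$. By uniqueness and analyticity, $(\partial_u+\partial_v)h_*=0$, so $h_*$ is a function of $y$. It is continuous at $y=0$ and satisfies $h_*(\sqrt q\,y)=-h_*(y)$. Hence it vanishes, a contradiction.

Next suppose $a_2e_2+a_3e_3+a_4e_4=0$ with $a_2\ne0$. Then $(u\partial_u+v\partial_v)h_*$ is constant, and the constant is zero by periodicity. So $h_*$ is invariant under all dilations, which again forces $h_*=0$. Clearly $e_3$ and $e_4$ are independent, and $e_1$ has a different eigenvalue from the others. Thus $\dim G=4$.

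If $f(0)=f'(0)=0$, then $L^j\Gamma f\to0$ in $X^1$ by (4.1). All eigenvalues on $\operatorname{ran}P$ have modulus at least one, so $P\Gamma f=0$. Consequently $P\Gamma f\in G$ for every smooth $f$.

Now let $(a_1,a_2)\in\operatorname{ran}P$, and put $f=(\lambda_*^0)^{-1}\int_{-1}^va_2$. Then $f(-1)=0$ and $\Gamma f=(f\partial_vh_*^0,\,a_2)$. Hence
$$(a_1,a_2)=P(a_1-f\partial_vh_*^0,\,0)+P\Gamma f.\qquad\square$$

## 5 Stable manifold

In this section we prove assertions (i)–(iii) of Theorem 1.3. The first step uses the implicit function theorem in a sequence space, as in Irwin [11].

Let $\mathcal X$ be the space of sequences $\mathbf w=(w_j)_{j\ge0}$ in $X^1$ with finite norm $\sup_j\gamma^{-j}\|w_j\|_{X^1}$. In terms of $w_j$, the deviation from $z_*^0$, the orbits of the renormalization map solve
$$w_{j+1}=Lw_j+N_j,\qquad N_j=N(w_j,\sigma^{2j}\varepsilon,c).\tag{5.1}$$

**Lemma 5.1.** *There is a $C^1$-map $\Psi$ from a neighborhood of $(z_*^0,0,0)$ in $X^1\times\mathbb R^2$ to $\operatorname{ran}P$, with $\Psi(z_*^0,0,c)=0$ and $\partial_z\Psi(z_*^0,0,0)=P$, such that the following holds.*

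*If $\Psi(z_*^0+w_0,\varepsilon,c)=0$, then the solution of (5.1) exists for all $j$ and satisfies*
$$\|\mathbf w\|_{\mathcal X}\le\mathrm{const}\,(\|w_0\|_{X^1}+|\varepsilon|).$$
*It is a $C^1$-function of $((I-P)w_0,\varepsilon,c)$ with values in $\mathcal X$. Conversely, every sufficiently small solution $\mathbf w\in\mathcal X$ of (5.1) with small $\varepsilon,c$ satisfies $\Psi(z_*^0+w_0,\varepsilon,c)=0$.*

**Proof.** There are $\gamma_1<\gamma<\gamma_2<1$ such that, for $j\ge0$,
$$\|L^j(I-P)\|\le\mathrm{const}\,\gamma_1^j,\qquad \|L^{-j}P\|\le\mathrm{const}\,\gamma_2^{-j}.$$
Hence a small $\mathbf w\in\mathcal X$ solves (5.1) with $(I-P)w_0=\xi$ if and only if
$$w_j=L^j\xi+\sum_{i<j}L^{j-1-i}(I-P)N_i-\sum_{i\ge j}L^{j-1-i}PN_i .\tag{5.2}$$
The two sums define bounded operators of $(N_i)\in\mathcal X$.

Since $N(0,0,c)=0$, we can write $N(w,\varepsilon,c)=M(w,\varepsilon,c)(w,\varepsilon)$ with a smooth operator-valued function $M$. Its derivatives up to order two are bounded near the origin. As $\sigma^2<\gamma<1$, it follows that $(\mathbf w,\varepsilon,c)\mapsto(N_j)$ is $C^1$ with values in $\mathcal X$. Its derivative in $\mathbf w$ vanishes at the origin.

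The implicit function theorem gives a locally unique $C^1$-solution $\mathbf w(\xi,\varepsilon,c)$ of (5.2), with $\mathbf w(0,0,c)=0$. Let $\psi(\xi,\varepsilon,c)=Pw_0$. Then $\partial_\xi\psi(0,0,0)=0$, and we set
$$\Psi(z_*^0+w_0,\varepsilon,c)=Pw_0-\psi((I-P)w_0,\varepsilon,c).\qquad\square$$

**Proof of Theorem 1.3 (i), (ii).** Let $z$ solve (1.6), (1.7), and put
$$\mathcal Z(h_0,\varepsilon,p)=(Sz^p)(-1,\cdot).$$
For small $p$ this uses only values of $z$ in $T$, since $-1<-q<-q/2$ and $q\delta<\delta$.

We claim that $\mathcal Z$ is $C^1$ from a neighborhood of $(h_*^0,0,0)$ in $C^2\times\mathbb R\times\mathbb R^4$ to $X^1$. By Lemma 3.2 and (1.6), the functions $z$, $\partial_uz$ and $\partial_vz$ depend smoothly on $(h_0,\varepsilon)$ as elements of $Y^1$. On functions with this regularity, restriction to the moving segment is Lipschitz in $p$ in the operator norm. Its $p$-derivative consists of restrictions of $\partial_uz$ and $\partial_vz$, and these are jointly continuous. This proves the claim. At $(h_*^0,0,0)$ we have
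$$\partial_{h_0}\mathcal Z\,a=L(a,0),\qquad \partial_{p_i}\mathcal Z=Le_i .$$

The function $Sz^p$ solves the system with parameters $\sigma^2\varepsilon'$ and $c=p_4$, where $\varepsilon'=(1+p_3)^{-2}\varepsilon$. Define
$$\Phi(h_0,\varepsilon,p)=\Psi\big(\mathcal Z(h_0,\varepsilon,p),\,\sigma^2\varepsilon',\,p_4\big).$$
At the base point, $\partial_p\Phi$ is an isomorphism from $\mathbb R^4$ onto $G$.

Choose a projection $\Pi$ of $\operatorname{ran}P$ onto $G$. The equation $\Pi\Phi=0$ has a locally unique $C^1$-solution $p=p(h_0,\varepsilon)$. Thus $\Phi=0$ reduces to the $n$ equations
$$\chi(h_0,\varepsilon):=(I-\Pi)\Phi(h_0,\varepsilon,p(h_0,\varepsilon))=0 .$$
At the base point, $\partial_{h_0}\chi\,a=(I-\Pi)LP(a,0)$. The operator $L$ is invertible on $\operatorname{ran}P$ and maps $G$ onto itself. By Lemma 4.3, there is an $n$-dimensional space $H\subset C^\infty$ which $\partial_{h_0}\chi$ maps isomorphically onto $\ker\Pi$.

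Let $H'=\ker\partial_{h_0}\chi$ at the base point, so that $C^2=H'\oplus H$. Take $\mathcal U-h_*^0$ to be a suitable product of small balls in $H'$ and $H$. For small $\varepsilon$, the zero set of $\chi(\cdot,\varepsilon)$ in $\mathcal U$ is then a $C^1$-graph over the ball in $H'$. Smooth functions are dense in $H'$, and $H\subset C^\infty$. So they are dense in this graph.

It remains to identify the graph with $\mathcal M_\varepsilon$. Suppose that (1.9) holds with $\eta$ small enough. Then
$$w_j=(S^{j+1}z^p)(-1,\cdot)-z_*^0\tag{5.3}$$
is a small solution of (5.1) in $\mathcal X$, with parameters $(\sigma^2\varepsilon',p_4)$. Lemma 5.1 gives $\Phi=0$. Hence $p=p(h_0,\varepsilon)$ and $\chi=0$.

Conversely, suppose $\chi=0$. Lemma 5.1 gives an orbit, and Lemma 3.2 gives a solution on $T$ for each of its points. Undo the magnifications. The resulting solutions on the regions $q^jT$ agree on overlaps by uniqueness, and they extend $z^p$. Lemma 5.1 and (3.7) yield the estimate in (ii). After shrinking $\mathcal U$ and $\varepsilon_0$, this estimate implies $|p|\le\eta$ and (1.9). □

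**Proof of Theorem 1.3 (iii).** The union of the regions $q^jT$, $j\ge1$, contains the wedge
$$\{-q\le u<0,\ u\le v\le\delta|u|\}.$$
Together with the solution on $T$, this covers the stated neighborhood.

By (1.9) and (1.6), $S^jz^p\to z_*$ in $C^1(T)$. By (3.6), the corresponding functions $\phi$ converge in $C^1(T)$, and $\Omega$, $g$, $\tilde g$ converge uniformly. For small $\eta$ and $\varepsilon_0$, formula (2.4) gives $\partial_ur<0<\partial_vr$ and a positive lower bound for $1-2m/r$.

The proper time spent by the center in $q^jT$ is $O(\sigma^j)$, which is summable. Finally, the scalar curvature is $R=2\mathbf g^{-1}(d\phi,d\phi)+8\varepsilon V(\phi)$. For the solution $z^p$ this gives
$$\sigma^{2j}R(q^ju,q^jv)\to R_*(u,v)\quad\text{uniformly on }T.$$
By analyticity, $R_*$ does not vanish identically on $T\cap\{v<0\}$. Hence $R$ is unbounded. □

## 6 Solution regularity

We prove Theorem 1.3 (iv). Let $h_0\in\mathcal M_\varepsilon\cap C^k$, and let $w_j$ be given by (5.3). By Lemma 3.2, all $w_j$ belong to $X^k$. Since $\operatorname{ran}P$ is a finite-dimensional subspace of $X^k$,
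$$\|Pw_j\|_{X^k}\le\mathrm{const}\,\|w_j\|_{X^1}=O(\gamma^j).$$

Choose an equivalent norm on $\ker P\cap X^k$ in which $\|L\|\le\gamma'<\gamma$. Let $a_j$ be the norm of $(I-P)w_j$. From (5.1) and (3.8) we get
$$a_{j+1}\le(\gamma'+\mathrm{const}\,\gamma^j)\,a_j+\mathrm{const}\,\gamma^j .$$
For large $j$ the bracket is at most $(\gamma'+\gamma)/2$. Therefore $a_j=O(\gamma^j)$, and (3.7) gives the convergence in $Y^k$.

Now let $h_0$ be smooth. Then all $v$-derivatives of $z$ are continuous. Suppose that $\partial_u^i\partial_v^jz$ is continuous for all $i\le l$ and all $j$. We have
$$\partial_uA_if=A_i\partial_uf+(A_i-A_{i+1})\partial_vf,\qquad \vartheta=(h-\phi)\,A_0\partial_v(h-\phi).$$
By (3.6), the function $F(z,\varepsilon,c)=\partial_uz$ then has the same property. Induction on $l$ shows that $z$ is smooth. □

## 7 Scaling law

We prove Theorem 1.4. By hypothesis, $\Lambda$ is a simple eigenvalue that strictly dominates the rest of the spectrum. Let $e$ be an eigenvector, and let $\pi$ be the functional with $\pi L=\Lambda\pi$ and $\pi e=1$. Choose an equivalent norm on $X^1$ such that $\|e\|=1$, $\|L\|=\Lambda$, and $\|L|_{\ker\pi}\|<\Lambda$.

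Put $\nu=\|h_0-h_*^0\|_{C^2}+|\varepsilon|$, and for $j\ge1$ set
$$x_j(t)=(S^jz_t^p)(-1,\cdot),\qquad \mathcal R_j=\mathcal R(\cdot,\sigma^{2j}\varepsilon',p_4).$$
Then $x_{j+1}=\mathcal R_j(x_j)$. By Theorem 1.3 (ii), for $x$ near $z_*^0$,
$$\|\mathcal R_j'(x)-L\|\le\mathrm{const}\,\big(\nu\gamma^j+\|x-x_j(0)\|\big).\tag{7.1}$$

*Step 1: the constant $\kappa$.* By (7.1), the vectors $f_j=\Lambda^{-j}x_j'(0)$ satisfy
$$f_{j+1}=\Lambda^{-1}Lf_j+O(\nu\gamma^j\|f_j\|).$$
Hence they are bounded, $\pi f_j$ converges, and their components in $\ker\pi$ tend to zero. So $f_j\to\kappa e$, where $\kappa=\kappa(a)$ is a bounded linear functional of $a=\partial_th_t|_{t=0}$.

As $\nu\to0$, this functional tends to $a\mapsto\pi(a,0)$. The limit is nonzero by Lemma 4.3, because $\pi$ vanishes on $G$. Thus the functional $\kappa$ is nonzero for small $\nu$.

Next take a $C^1$-curve $\hat h_t$ inside $\mathcal M_\varepsilon$ through $h_0$, with tangent $\hat a$, solutions $\hat z_t$ and parameters $p(t)$. By Lemma 5.1, the $t$-derivative of $(S^j\hat z_t^{p(t)})(-1,\cdot)$ at $t=0$ is bounded in $j$. It is the sum of two terms.

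- The variation of the data contributes $\Lambda^j(\kappa(\hat a)e+o(1))$.
- The variation of $p$ acts on $S^jz_0^p$ as an infinitesimal affine symmetry (1.8) with coefficients $O(q^{-j})$. By Theorem 1.3 (iv) with $k=2$, it contributes $O(q^{-j})$ in $X^1$.

Since $\Lambda>1/q$, we get $\kappa(\hat a)=0$. So the kernel of $\kappa$ is the tangent space of the hypersurface $\mathcal M_\varepsilon$, and $\kappa\ne0$ for a transversal curve.

*Step 2: a Lipschitz bound.* For $i\le j$, let $\mathcal B_{ij}$ be the ball about $x_i(0)$ with radius $s_1\Lambda^{i-j}$. On this ball, (7.1) gives
$$\|\mathcal R_i'\|\le\Lambda\big(1+\mathrm{const}\,(\nu\gamma^i+s_1\Lambda^{i-j})\big).$$
For small $\nu$ and $s_1$, the product of the brackets over $1\le i<j$ is at most $2$. By induction on $l\le j$, the map $\mathcal R_{l-1}\circ\dots\circ\mathcal R_i$ is defined on the concentric ball of half the radius, with Lipschitz constant $2\Lambda^{l-i}$.

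*Step 3: the limit.* Let $0<|s|\le s_0:=s_1/12$; the case $s=0$ is contained in Theorem 1.3. Fix $i_0$ with $\|f_{i_0}\|\le2|\kappa|$, and put $d_i=x_i(t_j)-x_i(0)$. For large $j$ we have $\|d_{i_0}\|\le3|s|\Lambda^{i_0-j}$. Step 2 then gives
$$\|d_i\|\le6|s|\Lambda^{i-j}\qquad\text{for }i_0\le i\le j.$$
The errors $\tilde d_i=d_i-t_jx_i'(0)$ satisfy $\tilde d_{i_0}=o(t_j)$ and
$$\tilde d_{i+1}=\mathcal R_i'(x_i(0))\,\tilde d_i+O(\|d_i\|^2).$$
Summing with the bound of Step 2, we obtain
$$\|\tilde d_i\|\le o(1)\Lambda^{i-j}+\mathrm{const}\;s^2\Lambda^{2(i-j)},$$
where $o(1)$ refers to $j\to\infty$ and is uniform in $i$. For fixed $l\ge0$ it follows that
$$\limsup_{j\to\infty}\|x_{j-l}(t_j)-z_*^0-s\Lambda^{-l}e\|\le\mathrm{const}\;s^2\Lambda^{-2l}.$$

Let $\mathcal R_\infty=\mathcal R(\cdot,0,0)$. Apply $l$ further steps, using Step 2 and the uniform convergence $\mathcal R_i\to\mathcal R_\infty$. This gives
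$$\limsup_{j\to\infty}\|x_j(t_j)-\mathcal R_\infty^l(z_*^0+s\Lambda^{-l}e)\|\le\mathrm{const}\;s^2\Lambda^{-l}.$$
Hence the sequences $x_j(t_j)$ and $\mathcal R_\infty^l(z_*^0+s\Lambda^{-l}e)$ converge to a common limit. The second sequence involves neither the curve nor the potential. The case $l=0$ shows that the limit equals $z_*^0+se+O(s^2)$. Let $W_s$ be the massless solution with this limit as data. Lemma 3.2 gives the convergence in $Y^1$. □
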